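\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\ot}{\otimes}
\newcommand{\ve}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
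\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\FPdim}{\operatorname{FPdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Rep}{\mathcal{R}ep}
\newcommand{\Vect}{\mathcal{V}ect}
\newcommand{\Ver}{\mathcal{V}er}

\title{Cosimplicial monoids and Ocneanu rigidity\\ of braided fusion categories in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over an algebraically closed field of characteristic $p$ there are only finitely many braided fusion categories with a given Grothendieck ring. No assumption is made on the global dimension, so the deformation cohomology need not vanish.

We use a homotopy on the cosimplicial monoid which controls deformations of a tensor category. It shows that the deformation complex of a braided fusion category is quasi-isomorphic, as an $E_3$-algebra, to that of its symmetric centre. We deduce that every lifting of the symmetric centre to characteristic zero extends to the whole category. We also obtain rank-finiteness for braided fusion categories with super-Tannakian symmetric centre, and hence for all braided fusion categories in characteristics $2$ and $3$.
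\end{abstract}

\begin{center}2020 Mathematics Subject Classification: 18M20, 18M15, 16T05\end{center}
\begin{center}Keywords: cosimplicial algebras, deformation complexes, fusion categories, Ocneanu rigidity, liftings\end{center}

\tableofcontents

\section{Introduction}

A fusion category is determined by its Grothendieck ring together with a solution of a finite system of polynomial equations. Ocneanu rigidity says that in characteristic zero this system has finitely many solutions up to equivalence. The proof by Etingof, Nikshych and Ostrik \cite{eno} contracts the deformation complex of Davydov and of Crane and Yetter \cite{da,cy} by a homotopy which divides by the global dimension. In characteristic $p$ the same argument works when the global dimension is non-zero, and it then also lifts the category to characteristic zero \cite[Section 9]{eno}, \cite{et}. For Hopf algebras these results go back to \cite{st,eg}.

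When the global dimension is zero the deformation cohomology need not vanish, and whether Ocneanu rigidity still holds is a basic open problem. In this paper we solve it for braided categories. Let $k$ be an algebraically closed field of characteristic $p>0$.

\begin{quote}
\emph{For every $M$ there are, up to braided equivalence, finitely many braided fusion categories over $k$ of Frobenius--Perron dimension at most $M$} (Theorem \ref{main}).
\end{quote}

\noindent The same holds for the fusion categories Morita equivalent to braided ones (Corollary \ref{morita}). We do not settle the problem for arbitrary fusion categories. To our knowledge the theorem is new even for symmetric categories, apart from the super-Tannakian ones, where it follows from Nagata's description of linearly reductive group schemes (see \cite{aov,ma}).

Batanin and Davydov \cite{bd} view the deformation complex of a tensor functor as a cosimplicial monoid, and measure its commutativity by linking numbers. The monoid of a functor is $1$-commutative and the monoid of a category is $2$-commutative. This produces explicit homotopies, which assemble into an $E_2$- and an $E_3$-structure respectively. We use a similar homotopy with coefficients (Lemma \ref{homotopy}). It replaces the averaging of \cite{eno} and involves no division by a dimension. It kills all coefficients which braid non-trivially, much as encircling does in characteristic zero \cite{mu}. The outcome is that the deformation cohomology of a braided fusion category $\B$ coincides with that of its symmetric centre $\E$ (Theorem \ref{centre}).

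It follows that every lifting of $\E$ extends to a lifting of $\B$, and that the same is true for braided liftings (Theorem \ref{lift}). Combined with the rank-finiteness theorems in characteristic zero \cite{bnrw,jmnr}, this gives rank-finiteness in characteristic $p$ whenever $\E$ is super-Tannakian (Corollary \ref{rank}). For $p=2,3$ this condition always holds.

In the second part of the paper we treat symmetric categories. Here we use Ostrik's fibre functor $F$ to the Verlinde category \cite{os}. The $2$-commutative monoid of the category is a retract of the $1$-commutative monoid of $F$ (Lemma \ref{retract}). This is not yet enough, because a deformation of the category can be hidden in the bracket obstruction of \cite{bd} to deforming $F$ (Remark \ref{bracket}). We show that this does not happen for symmetric deformations, by trivialising them over a flat cover (Proposition \ref{flat}).

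We rely on the theory of finite tensor categories \cite{eo}, on Shimizu's double centraliser theorem \cite{sh}, and on the description of deformation cohomology with coefficients due to Faitg, Gainutdinov, Haferkamp and Schweigert \cite{ghs,fgs}.

\section{Cosimplicial monoids of endomorphisms}

Throughout, $k$ is algebraically closed of characteristic $p>0$. We often write tensor products of objects by juxtaposition, and we suppress constraints unless they are being deformed. A \emph{tensor subcategory} is a full subcategory closed under subquotients, direct sums, tensor products and duals. The set of isomorphism classes of simple objects of $\C$ is $\Irr\C$.

\subsection{Deformation complexes}

Let $F:\C\to\D$ be a tensor functor between fusion categories. Denote by $E(F)(n)$ the algebra of natural endomorphisms of $F(X_1\cdots X_n)$. The coface maps are
$$\partial_0a=1\ot a,\qquad (\partial_ia)_{X_1,\dots,X_{n+1}}=a_{X_1,\dots,X_iX_{i+1},\dots,X_{n+1}}\quad(1\le i\le n),\qquad \partial_{n+1}a=a\ot 1 ,$$
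and the codegeneracies insert the unit object $\one$. We write $H^*(F)$ for the cohomology of $\partial=\sum(-1)^i\partial_i$. For the identity functor we write $E(\C)$ and $H^*(\C)$.

The cosimplicial monoid $E(F)$ is $1$-commutative: endomorphisms of disjoint groups of factors commute. The monoid $E(\C)$ is $2$-commutative: by naturality, $a_{\dots,X_i\cdots X_j,\dots}$ commutes with all morphisms applied to the group $X_i\cdots X_j$. By \cite{bd} their total complexes are naturally an $E_2$- and an $E_3$-algebra.

If $F$ is a symmetric functor between symmetric categories, then $E(F)(2)$ carries the involution
$$(t\phi)_{X,Y}=F(c_{Y,X})\,\phi_{Y,X}\,F(c_{X,Y}).$$

\subsection{Coefficients}

Let $\A$ be a tensor subcategory of a fusion category $\B$. Denote by $\Z_\A$ the category of objects $W\in\B$ equipped with a half-braiding $\gamma^W_X:WX\to XW$ for $X\in\A$. Thus $\Z=\Z_\B$ is the Drinfeld centre. The category $\Z_\A$ is dual to $\A\boxtimes\B^{op}$ with respect to the module category $\B$. So it is a finite tensor category \cite{eo}, in general not semisimple.

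\begin{defin}
For $V,W\in\Z_\A$ let $E(\A;V,W)(n)$ be the space of natural transformations
$$x_{X_1,\dots,X_n}:X_1\cdots X_nV\to X_1\cdots X_nW,\qquad X_i\in\A .$$
The cofaces $\partial_0,\dots,\partial_n$ are as above, and
$$\partial_{n+1}x=(1\ot\gamma^W_{X_{n+1}})\,(x\ot 1_{X_{n+1}})\,(1\ot\gamma^V_{X_{n+1}})^{-1}.$$
We put $E(\A;W)=E(\A;\one,W)$ and denote its cohomology by $H^*(\A;W)$.
\end{defin}

Duality identifies $E(\A;V,W)$ with $E(\A;WV^*)$, and $E(\A;\one)=E(\A)$. The next lemma is a special case of results of \cite{ghs,fgs}.

\begin{lem}\label{ext}
The functors $H^*(\A;-)$ form a $\delta$-functor on $\Z_\A$, isomorphic to $\Ext^*_{\Z_\A}(\one,-)$.
\end{lem}
\begin{proof}
The complex $E(\A;W)$ is exact in $W$ because $\B$ is semisimple, and $H^0(\A;W)=\Hom_{\Z_\A}(\one,W)$. It remains to check effaceability. The forgetful functor to $\B$ has the right adjoint $Q(V)=\bigoplus_{X\in\Irr\A}XVX^*$, and $W$ embeds in $Q(W)$. An $n$-cochain with coefficients in $Q(V)$ is a natural transformation $X_1\cdots X_nX\to X_1\cdots X_nXV$ in $n+1$ variables, and in these terms the last coface merges $X_{n+1}$ with $X$. Setting the last variable equal to $\one$ is an extra codegeneracy, so $H^{>0}(\A;Q(V))=0$.
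\end{proof}

Let $U:\Z\to\Z_\A$ be the functor which restricts half-braidings, and let $U^r$ be its right adjoint. Recall that a tensor functor is \emph{surjective} if every object of the target is a subquotient of an object in the image. We use two facts about finite tensor categories \cite[Theorems 2.5 and 3.46]{eo}. A surjective tensor functor preserves projective objects, and the functor dual to an inclusion is surjective. They show that $U$ preserves projectives, so $U^r$ is exact.

\begin{lem}\label{shapiro}
There is a natural isomorphism $H^*(\B;U^rV)\cong H^*(\A;V)$. Under it the restriction map $H^*(\B;W)\to H^*(\A;UW)$ is induced by the unit $W\to U^rUW$.
\end{lem}
\begin{proof}
Restriction of cochains followed by the counit is a morphism of $\delta$-functors of $V$, and it is bijective in degree zero. Both $\delta$-functors are effaceable by Lemma \ref{ext}, since $U^r$ preserves injectives. The last assertion follows from a triangle identity.
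\end{proof}

\subsection{The homotopy}

For $S,Y\in\Z$ consider the morphisms in $\Z$
$$\delta=(\gamma^Y_S)^{-1}-\gamma^S_Y:\ SY\to YS,\qquad d=(\delta\ot 1)(1\ot \mathrm{coev}_Y):\ S\to YSY^* .$$
They vanish exactly when $S$ and $Y$ centralise each other, that is, when their double braiding is the identity. The homotopy below resembles the $\cup_1$-product formula of \cite{bd}, with the object $Y$ in place of a cochain of degree zero.

\begin{lem}\label{homotopy}
The map $H^*(\B;S)\to H^*(\B;YSY^*)$ induced by $d$ is zero.
\end{lem}
\begin{proof}
By duality it suffices to show that the map
$$E(\B;\one,S)\to E(\B;Y,YS),\qquad x\mapsto(1\ot\delta)(x\ot 1_Y)$$
is null-homotopic. For $x$ of degree $n$ and $0\le i\le n-1$ put
$$(h_ix)_{X_1,\dots,X_{n-1}}=(\Gamma_i\ot 1_S)\ x_{X_1,\dots,X_i,Y,X_{i+1},\dots,X_{n-1}}\ \Gamma_i^{-1},\qquad \Gamma_i=1\ot\gamma^Y_{X_{i+1}\cdots X_{n-1}} .$$
Directly from the definitions, on cochains of degree $n$,
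$$h_i\partial_j=\partial_jh_{i-1}\quad(j<i),\qquad h_i\partial_j=\partial_{j-1}h_i\quad(j>i+1).$$
The cochains $h_i\partial_{i+1}x$ and $h_{i+1}\partial_{i+1}x$ evaluate $x$ on the merged arguments $YX_{i+1}$ and $X_{i+1}Y$. Since $x$ commutes with the morphism $\gamma^Y_{X_{i+1}}$ between these arguments, which is the $2$-commutativity, we have
$$h_i\partial_{i+1}=h_{i+1}\partial_{i+1}\qquad(0\le i\le n-1).$$
So $h=\sum(-1)^ih_i$ satisfies $h\partial+\partial h=h_0\partial_0-h_n\partial_{n+1}$. Finally,
$$h_0\partial_0x=(1\ot(\gamma^Y_S)^{-1})(x\ot 1_Y),\qquad h_n\partial_{n+1}x=(1\ot\gamma^S_Y)(x\ot 1_Y),$$
the first by naturality of $\gamma^Y$ and the second by definition.
\end{proof}

\section{Deformation theory of braided fusion categories}

In this section $\B$ is a braided fusion category with braiding $c$. Its \emph{symmetric centre} $\E$ is the subcategory of objects which centralise all of $\B$.

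\subsection{Reduction to the symmetric centre}

The braiding and its inverse embed $\B$ into $\Z$ in two ways, $X\mapsto(X,c_{X,-})$ and $X\mapsto(X,c_{-,X}^{-1})$. The embeddings agree on $\E$. We regard $\B$ as a subcategory of $\Z$ by means of the first one. Let $\K\subset\Z$ be the tensor subcategory generated by both images.

Write $\D'$ for the centraliser in $\Z$ of a tensor subcategory $\D$. We use the following theorem \cite[Theorem 1.1 and Section 4]{sh}, which holds in any characteristic: in the centre of a finite tensor category every tensor subcategory satisfies $\D''=\D$.

\begin{lem}\label{K}
The category $\K$ is semisimple, $\K'=\E$ and $\E'=\K$.
\end{lem}
\begin{proof}
The tensor functor $\B\boxtimes\B^{rev}\to\K$ is surjective, so it preserves projectives. Hence $\one$ is projective in $\K$, and $\K$ is semisimple. An object $W\in\Z$ centralises the first copy of $\B$ if and only if $\gamma^W_X=c_{X,W}^{-1}$ for all $X$. It centralises the second copy if and only if $\gamma^W_X=c_{W,X}$ for all $X$. Thus $\K'=\E$, and $\E'=\K''=\K$.
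\end{proof}

\begin{lem}\label{kill}
If $S$ is a simple object of $\K$ which is not in $\E$, then $H^*(\B;S)=0$.
\end{lem}
\begin{proof}
Since $S\notin\K'$, there is $Y\in\K$ for which $d:S\to YSY^*$ is non-zero. As $S$ is simple and $\K$ is semisimple, $d$ is a split monomorphism. So the map which it induces on cohomology is injective. By Lemma \ref{homotopy} this map is zero.
\end{proof}

\begin{thm}\label{centre}
For every $W\in\B\subset\Z$ the restriction map $H^*(\B;W)\to H^*(\E;W)$ is an isomorphism. In particular, the deformation complexes of $\B$ and $\E$ are quasi-isomorphic $E_3$-algebras.
\end{thm}
\begin{proof}
Let $U:\Z\to\Z_\E$ be as above, put $L=U^rUW$, and let $\epsilon:UL\to UW$ be the counit. We first show that $L\in\E'$.

For $X\in\E$ and $V\in\Z_\E$ put $m_V=c_{X,V}\gamma^V_X$. This automorphism of $VX$ is natural in $V$. For $V\in\Z$ it is the double braiding, and $m_W=1$. Hence $(\epsilon\ot 1)m_L=\epsilon\ot 1$. By adjunction and rigidity the map
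$$\Hom_\Z(LX,LX)\to\Hom_{\Z_\E}(U(LX),U(WX)),\qquad f\mapsto(\epsilon\ot 1)f$$
is bijective. Therefore $m_L=1$, and $L\in\E'=\K$.

The unit $W\to L$ is a monomorphism in the semisimple category $\K$, so $L=W\oplus L_1$. For $X\in\E$ naturality of $c$ gives
$$\Hom_\Z(X,W)=\Hom_\B(X,W)=\Hom_{\Z_\E}(UX,UW)=\Hom_\Z(X,L).$$
So no simple summand of $L_1$ lies in $\E$, and $H^*(\B;L_1)=0$ by Lemma \ref{kill}. Now apply Lemma \ref{shapiro}.

For $W=\one$ restriction is a morphism of $2$-commutative cosimplicial monoids, so it respects the $E_3$-structures of \cite{bd}.
\end{proof}

\subsection{Liftings}\label{liftings}

Fix a based ring with structure constants $N_{ij}^l$. It determines a semisimple category with a tensor product bifunctor, and both make sense over any commutative ring $R$. An \emph{associator} over $R$ is a solution of the pentagon equation for this bifunctor. Associators form an affine scheme of finite type, and so do pairs consisting of an associator and a braiding. The \emph{gauge group}
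$$\GG=\prod_{i,j,l}GL(N_{ij}^l)$$
of natural automorphisms of the bifunctor acts on these schemes. Fusion categories in the same orbit are equivalent. We need not normalise associators, since the unit constraints can be recovered from the rest of the structure.

Let $R$ be a complete Noetherian local ring with maximal ideal $\m$ and residue field $k$. A \emph{lifting} of a fusion category to $R$ is an associator over $R$ which reduces to the given one. A \emph{braided lifting} lifts the braiding as well. If $R$ is a domain, a lifting defines a fusion category with the same Grothendieck ring over the algebraic closure of its field of fractions. Indeed, rigidity amounts to the non-vanishing of certain entries of the associator, and these entries are units.

We recall the usual obstruction theory \cite{da,cy}, \cite[Section 9]{eno}. Let $\mathfrak a\subset R$ be an ideal with $\m\mathfrak a=0$. Extend an associator over $R/\mathfrak a$ arbitrarily to $R$. The failure of the pentagon equation is then a cocycle in $E(\B)(4)\ot\mathfrak a$, and changing the extension changes it by a coboundary. Two associators which agree modulo $\mathfrak a$ differ by a $3$-cocycle, and gauge transformations change it by coboundaries. In the same way, half-braidings on an object $V$ have obstructions in degree $2$ of $E(\B;V,V)\ot\mathfrak a$, and they differ by $1$-cocycles.

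\begin{thm}\label{lift}
Let $\B$ be a braided fusion category with symmetric centre $\E$.
\begin{enumerate}
\item Every lifting of $\E$ to $R$ extends to a lifting of $\B$. If $R$ is Artinian, any two extensions are related by an element of $\GG(R)$.
\item Every braided lifting of $\E$ to $R$ extends to a braided lifting of $\B$.
\end{enumerate}
\end{thm}
\begin{proof}
For $V\in\B$ let $N(V)$ be the kernel of the restriction $E(\B;V,V)\to E(\E;V,V)$. Restriction is surjective, since it only forgets the components indexed by tuples of simple objects not all in $\E$. By Theorem \ref{centre} with $W=VV^*$, the complex $N(V)$ is acyclic. It vanishes in degree zero, so it has no non-zero $1$-cocycles.

(1) Proceed by induction over the rings $R/\m^n$. At each step choose the extension so that it agrees with the prescribed one on $\E$. The obstruction is then a $4$-cocycle of $N(\one)$, so it can be removed without changing anything on $\E$. The difference of two solutions is a $3$-cocycle of $N(\one)$. It can be removed by a gauge transformation which is trivial on $\E$. Such gauge transformations lift to the next ring, so the induction continues.

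(2) Let $\B_R\supset\E_R$ be given by (1). The same induction, applied to $N(V)$, proves the following.

\smallskip
$(*)$ \emph{A half-braiding of $V$ with $\E_R$ which lifts $c_{V,-}$ extends uniquely to a half-braiding of $V$ with $\B_R$ which lifts $c_{V,-}$.}
\smallskip

By uniqueness, the extension in $(*)$ is compatible with direct sums and tensor products. It is also compatible with any morphism $f:V\to V'$ which commutes with the given half-braidings. To see this, apply uniqueness to the automorphism $\left(\begin{smallmatrix}1&0\\ f&1\end{smallmatrix}\right)$ of $V\oplus V'$.

Let $\tilde c$ be the braiding of $\E_R$. For $X\in\E$ the half-braiding $\tilde c_{-,X}^{\,-1}$ lifts $c_{-,X}^{-1}=c_{X,-}$. Extend it by $(*)$ and take the inverse. This defines $\tilde c_{V,X}$ for $V\in\B$ and $X\in\E$, natural and multiplicative in both variables. In particular $\tilde c_{V,-}$ is a half-braiding of $V$ with $\E_R$ which lifts $c_{V,-}$. Extend it by $(*)$ once more. The result is natural and multiplicative in $V$, so it is a braiding on $\B_R$.
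\end{proof}

\section{Deformation theory of symmetric fusion categories}

Let $\V=\Ver_p$ be the Verlinde category. It is a symmetric fusion category, equal to the category of vector spaces for $p=2$ and of super vector spaces for $p=3$. We use two results about it.
\begin{itemize}
\item Every symmetric fusion category $\E$ over $k$ admits a symmetric tensor functor $F:\E\to\V$ \cite[Theorem 1.5]{os}.
\item If $L\ne\one$ is a simple object of $\V$, then $\Sym^nL=0$ for $n\ge p$ \cite{eov}.
\end{itemize}
In this section we fix $\E$ and $F$. We denote their constraints by $a_0$, $c_0$ and $J_0$.

\subsection{Averaging}

\begin{lem}\label{retract}
The map $E(\E)\to E(F)$ has a linear retraction $\pi$ which commutes with the cofaces and with the involution $t$.
\end{lem}
\begin{proof}
Let $A\in\E$ be the value on $\one$ of the right adjoint of $F$. Let $u:\one\to A$ be the unit and $\epsilon:F(A)\to\one$ the counit. Since $\E$ is semisimple, there is $\lambda:A\to\one$ with $\lambda u=1$.

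Every $f:F(X)\to F(Y)$ has the form $(1\ot\epsilon)F(\tilde f)$ for a unique $\tilde f:X\to YA$. Put $\pi(f)=(1\ot\lambda)\tilde f$. The uniqueness of $\tilde f$ shows that
$$\pi(F(g))=g,\qquad \pi(F(g)fF(g'))=g\,\pi(f)\,g',\qquad \pi(1_{F(X')}\ot f)=1_{X'}\ot\pi(f).$$
As $F$ preserves the braiding, the morphism corresponding to $f\ot 1_{F(X')}$ is $(1\ot (c_0)_{A,X'})(\tilde f\ot 1)$. Naturality of $c_0$ with respect to $\lambda$ then gives $\pi(f\ot 1)=\pi(f)\ot 1$. These four identities show that $\pi$, applied componentwise, has the required properties.
\end{proof}

\begin{remark}\label{bracket}
By the lemma, a first order deformation of $\E$ is trivial if $F$ deforms along with it. This does not extend formally to higher orders. Suppose that the tensor structure of $F$ changes by $\phi$ at the first order, and the associator changes by $\alpha$ at the second. Then the class of $F(\alpha)$ is not zero, but equals the quadratic obstruction attached to $\phi$. For $p\neq2$ this obstruction is a multiple of the bracket $\{\phi,\phi\}$ of \cite{bd}. In characteristic zero this is how a quantum group deforms the category of representations of a Lie algebra while keeping a fibre functor. In characteristic $p$ the same issue arises at all orders, since a non-constant map can have zero differential. The next subsection deals with it.
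\end{remark}

\subsection{Symmetric deformations of the fibre functor}

The following lemma is Borel's argument carried out in $\V$. A stronger structure theorem is due to Venkatesh \cite{ve}. By \emph{elements} of an algebra in $\V$ we mean morphisms to it from $\one$.

\begin{lem}\label{borel}
Let $\OO$ be a commutative bialgebra in $\V$ with augmentation ideal $\n$. Write $\n/\n^2=\one^{\oplus r}\oplus W$, where $W$ has no summand $\one$. Then $\OO$ has a direct factor $\OO^0$, through which the counit factors, of the form
$$\OO^0\cong\big(k[[x_1,\dots,x_r]]\ot\Sym W\big)/(f_1,\dots,f_r).$$
Here the $f_i$ are elements of the form $x_i^{q_i}+\text{terms of higher order}$, and the $q_i$ are powers of $p$.
\end{lem}
\begin{proof}
The graded bialgebra $\gr_\n\OO$ is a quotient of $k[x_1,\dots,x_r]\ot\Sym W$, with primitive generators.

The primitive part of $\Sym W$ is $W$. Indeed, primitive parts add up under tensor products, so we may assume that $W$ is simple. Then $\Sym^nW=0$ for $n\ge p$. For $1<n<p$ the $(1,n-1)$-component of the coproduct, followed by the product, is multiplication by $n$. So there are no primitives in degree $n$.

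Suppose that a surjection of bialgebras
$$k[x_1,\dots,x_r]/(x_1^{q_1},\dots,x_j^{q_j})\ot\Sym W\to\gr_\n\OO$$
is bijective below degree $n\ge2$, with $q_1,\dots,q_j<n$. Its kernel in degree $n$ is primitive. So this kernel is zero unless $n$ is a power of $p$, and in that case it lies in the span of the $x_i^n$ with $i>j$. Since $k$ is perfect, a linear change of these variables makes the kernel the span of some of the $x_i^n$. As $\OO$ has finite length, by induction we arrive at
$$\gr_\n\OO\cong k[x_1,\dots,x_r]/(x_1^{q_1},\dots,x_r^{q_r})\ot\Sym W .$$

The simple summands of $\OO$ other than $\one$ generate a nilpotent ideal. So decomposing the Artinian ring $\Hom(\one,\OO)$ into local rings produces a direct factor $\OO^0$ with nilpotent augmentation ideal, and $\gr_\n\OO^0=\gr_\n\OO$. By semisimplicity of $\V$ we can lift the generators to $\OO^0$, and lift the relations $x_i^{q_i}$ to relations $f_i$ of the stated form. Comparison of the associated graded algebras shows that the $f_i$ generate all relations.
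\end{proof}

From now on $R$ is an Artinian local $k$-algebra with maximal ideal $\m$ and residue field $k$.

\begin{prop}\label{flat}
Let $\bar R=R/\mathfrak a$ be a non-zero quotient of $R$. Let $J$ be a symmetric tensor structure on $F$ over $\bar R$, for the constant constraints $(a_0,c_0)$, which reduces to $J_0$. Then there is a local $R$-algebra $R'$, free of finite rank as an $R$-module, such that $(F,J)$ and $(F,J_0)$ become isomorphic tensor functors over $R'/\mathfrak aR'$.
\end{prop}
\begin{proof}
Consider the object $\OO=\bigoplus_{X\in\Irr\E}F(X)^*\ot F(X)$ of $\V$. Using $J_0$ on the first factors and $J$ on the second ones makes $\OO\ot\bar R$ into a commutative algebra $\OO_J$ over $\bar R$. For a commutative $\bar R$-algebra $T$, algebra morphisms $\OO_J\to\one\ot T$ are the same as tensor transformations $(F,J)\to(F,J_0)$ over $T$. Modulo $\m$ we get a commutative bialgebra $\OO$, whose counit corresponds to the identity transformation. This is the usual Tannakian formalism \cite[Section 8]{de}.

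The idempotent defining $\OO^0$ lifts to $\OO_J$. It gives a direct factor $\OO_J^0$, which is flat over $\bar R$. Lift the generators of Lemma \ref{borel} to it. By Nakayama's lemma this gives a surjection $\bar R[[x]]\ot\Sym W\to\OO^0_J$. Each $f_i$ is sent into $\m\OO_J^0$, so it can be corrected to an element $\tilde f_i\equiv f_i\pmod\m$ of the kernel. The induced map
$$\big(\bar R[[x]]\ot\Sym W\big)/(\tilde f_1,\dots,\tilde f_r)\to\OO^0_J$$
is surjective, it is bijective modulo $\m$, and its target is flat. Hence it is an isomorphism.

Now send $W$ to zero. Let $g_i\in R[[x]]$ be any lifts of the images of the $\tilde f_i$ in $\bar R[[x]]$, and put $R'=R[[x]]/(g_1,\dots,g_r)$. Modulo $\m$ we have $g_i=x_i^{q_i}+\text{terms of higher order}$. These series form a regular sequence in $k[[x]]$, so $R'$ is free of finite rank over $R$.

By construction we have an algebra morphism $\OO_J\to\one\ot R'/\mathfrak aR'$. The corresponding tensor transformation reduces to the identity at the closed point, so it is invertible.
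\end{proof}

\subsection{Rigidity}

\begin{thm}\label{symrigid}
Let $(a,c)$ be a lifting of $\E$ to $R$ with symmetric braiding $c$. Suppose that $J_0$ lifts to a symmetric tensor structure $J$ on $F$ with respect to $(a,c)$. Then $(a,c)$ is obtained from $(a_0,c_0)$ by an element of $\GG(R)$ congruent to $1$ modulo $\m$.
\end{thm}
\begin{proof}
We use induction on the length of $R$. Choose a non-zero $\ve\in\m$ with $\m\ve=0$. Gauge transformations lift from $R/(\ve)$ to $R$, and they act on triples $(a,c,J)$. So by induction we may assume that $(a,c)$ is congruent to $(a_0,c_0)$ modulo $\ve$. The difference is given by a pair
$$(\alpha,\beta)\in E(\E)(3)\oplus E(\E)(2).$$

Apply Proposition \ref{flat} to the reduction of $J$ modulo $\ve$. Lift the resulting isomorphism to a natural automorphism of $F$ over $R'$, and transport $J$ along it. We obtain a symmetric tensor structure for $(a,c)$ over $R'$ which is congruent to $J_0$ modulo $\ve R'$. Since $R'$ is free over $R$, we have $\ve R'\cong R'/\m R'$. So this structure is $(1+\ve\phi)J_0$ for a unique $\phi\in E(F)(2)\ot R'/\m R'$.

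With suitable sign conventions for $\alpha$ and $\beta$, its compatibility with $a$ and $c$ reads
\begin{equation}\label{lin}
F(\alpha)=\partial\phi,\qquad F(\beta)=\phi-t\phi .
\end{equation}
These equations are linear, and their left hand sides are defined over $k$. Applying the residue map $R'/\m R'\to k$, we get a solution $\phi\in E(F)(2)$. By Lemma \ref{retract} the element $\psi=\pi(\phi)$ satisfies
$$\alpha=\partial\psi,\qquad\beta=\psi-t\psi .$$
These are the equations \eqref{lin} for the identity functor. They say that the gauge transformation $1+\ve\psi$ relates $(a,c)$ to $(a_0,c_0)$.
\end{proof}

\section{Finiteness theorems}

\subsection{Orbits}

Let a smooth affine group $G$ act on an affine scheme $\mathcal Y$, and let $f:\mathcal X\to\mathcal Y$ be a morphism, all of finite type over $k$. Call a point $x\in\mathcal X(k)$ \emph{rigid} if $f(\xi)\in G(R)\cdot f(x)$ for every $R$ as above and every $\xi\in\mathcal X(R)$ which reduces to $x$.

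\begin{lem}\label{orbits}
The images of the rigid points lie in finitely many orbits.
\end{lem}
\begin{proof}
Let $x$ be rigid and let $O$ be the orbit of $f(x)$. Let $\varphi$ be a function which vanishes on $\overline O$. Since $G$ is reduced, $\varphi$ vanishes on $G(R)\cdot f(x)$ for all $R$. Taking $R=\OO_{\mathcal X,x}/\m_x^n$, we see that $f^*\varphi\in\bigcap_n\m_x^n=0$. So a neighbourhood of $x$ is mapped to $\overline O$. As $O$ is open in $\overline O$, a smaller neighbourhood is mapped to $O$. The set of rigid points is quasi-compact, so finitely many such neighbourhoods cover it.
\end{proof}

\subsection{Ocneanu rigidity}

\begin{thm}\label{main}
For every $M$ there are, up to braided equivalence, finitely many braided fusion categories over $k$ of Frobenius--Perron dimension at most $M$. In particular, a based ring has finitely many braided categorifications over $k$.
\end{thm}
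\begin{proof}
The bound $M$ bounds the rank and the structure constants. So we may fix the Grothendieck ring of $\B$, and the based subring corresponding to its symmetric centre $\E$.

Consider first $\E$. It has a symmetric tensor functor $F$ to $\V$. Since $F$ preserves Frobenius--Perron dimensions, there are finitely many possibilities for the objects $F(X)$ with $X\in\Irr\E$. Fix one of them. Let $\mathcal Y$ be the scheme of pairs $(a,c)$ with $c$ symmetric. Let $\mathcal X$ be the scheme of triples $(a,c,J)$, where $J$ is a symmetric tensor structure on $F$. By Theorem \ref{symrigid}, every point of $\mathcal X$ which defines a fusion category is rigid. By Lemma \ref{orbits}, the possible associators of $\E$ lie in finitely many gauge orbits.

A gauge transformation of $\E$ extends to $\B$, so we may fix the associator $a_0$ of $\E$. Now let $\mathcal Y$ be the scheme of all associators for the Grothendieck ring of $\B$. Let $\mathcal X\subset\mathcal Y$ be the closed subscheme of those which restrict to $a_0$. Let $x\in\mathcal X(k)$ come from a braided fusion category with symmetric centre $\E$. An $R$-point of $\mathcal X$ which reduces to $x$ is an extension of the constant lifting of $\E$. By Theorem \ref{lift}(1) it is gauge equivalent to the constant extension. So $x$ is rigid, and by Lemma \ref{orbits} there are finitely many possibilities for $\B$ as a fusion category.

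Finally, a fusion category has finitely many braidings. A braiding assigns to every simple object $X$ the simple object $(X,c_{X,-})$ of $\Z$. The isomorphism class of this object determines $c_{X,-}$, because the automorphisms of $X$ are scalars. And $\Z$ has finitely many simple objects.
\end{proof}

\begin{cor}\label{morita}
Up to equivalence there are finitely many fusion categories over $k$ of Frobenius--Perron dimension at most $M$ which are Morita equivalent to braided fusion categories.
\end{cor}
\begin{proof}
Morita equivalence preserves the Frobenius--Perron dimension \cite{eo}, so by Theorem \ref{main} we may fix the braided category $\B$. The category in question is that of bimodules over the algebra $A=\underline{\mathrm{End}}(N)$ in $\B$, where $N$ is a simple object of a semisimple module category. The multiplicity of $X\in\Irr\B$ in $A$ is $\dim\Hom(XN,N)$, which is at most $\FPdim X$. So we may fix $A$ as an object.

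The category of $A$-bimodules is semisimple, so the second Hochschild cohomology of $A$ vanishes. Hence $A$ is a rigid point of the scheme of associative products on this object, with respect to the group of its automorphisms in $\B$. Now apply Lemma \ref{orbits}.
\end{proof}

\begin{cor}
The semisimple quasitriangular Hopf algebras over $k$ of a given dimension fall into finitely many twist equivalence classes.
\end{cor}
\begin{proof}
Their categories of modules are braided fusion categories of the given Frobenius--Perron dimension. Finite-dimensional Hopf algebras with equivalent tensor categories of modules are twist equivalent.
\end{proof}

\subsection{Rank-finiteness}

A symmetric fusion category is \emph{super-Tannakian} if it has a symmetric tensor functor to super vector spaces, or to vector spaces when $p=2$. By Ostrik's theorem, for $p=2,3$ every symmetric fusion category is super-Tannakian.

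\begin{cor}\label{rank}
A braided fusion category over $k$ with super-Tannakian symmetric centre has a braided lifting to the ring of Witt vectors $W(k)$. There are finitely many such categories of any given rank. In particular, for $p=2,3$ there are finitely many braided fusion categories over $k$ of any given rank.
\end{cor}
\begin{proof}
A linearly reductive supergroup scheme in characteristic $p>2$ is purely even \cite{ma}. So the symmetric centre is the category of representations of a finite linearly reductive group scheme $G$, with the symmetry possibly modified by a central involution. By Nagata's theorem (see \cite{aov}) we have $G=\Gamma\ltimes P^\vee$. Here $\Gamma$ is a finite group of order prime to $p$, and $P^\vee$ is the Cartier dual of a finite abelian $p$-group $P$.

The same data define a linearly reductive group scheme over $W(k)$, and hence a symmetric lifting of the centre. By Theorem \ref{lift}(2) it extends to a braided lifting of the whole category.

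It follows that the Grothendieck ring has a braided categorification in characteristic zero. In characteristic zero there are finitely many braided fusion categories of each rank \cite{jmnr}. So finitely many Grothendieck rings of the given rank occur, and Theorem \ref{main} applies to each of them.
\end{proof}

\section{Examples}

\begin{example}
Let $\B$ be the category of vector spaces graded by a finite abelian $p$-group $P\ne1$. Then $H^*(\B)=H^*(P,k)$ is non-zero in every degree. In particular $\B$ has non-trivial first order deformations, although $H^3(P,k^\times)$ is trivial. So Theorem \ref{main} cannot be proved by showing that $H^3(\B)$ vanishes.
\end{example}

\begin{example}
More generally, let $\B$ be any braided fusion category with symmetric centre $\E=\Rep(G)$, where $G=\Gamma\ltimes P^\vee$ is as above. Let $F:\E\to\Vect$ be the forgetful functor. The monoid $E(F)$ is the cobar complex of the group algebra of $G$, and $E(\E)$ consists of its $G$-invariants \cite{da,bd}. We have $H^*(F)=\Ext^*_{k[G]}(k,k)=H^*(P,k)$, where $k[G]$ is the algebra of functions. Taking invariants is exact, so Theorem \ref{centre} gives
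$$H^*(\B)\cong H^*(P,k)^\Gamma .$$
For $p=2$ this computes the deformation cohomology of every braided fusion category.
\end{example}

\end{document}
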